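\documentclass[11pt,a4paper]{amsart}
\usepackage{amsmath,amssymb,amsthm,esint}
\usepackage[colorlinks=true,linkcolor=blue,citecolor=blue]{hyperref}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}

\DeclareMathOperator{\Lip}{Lip}
\DeclareMathOperator{\dist}{dist}
\DeclareMathOperator{\diam}{diam}
\DeclareMathOperator{\supp}{supp}
\newcommand{\R}{\mathbb R}
\newcommand{\cD}{\mathcal D}
\newcommand{\cF}{\mathcal F}
\newcommand{\cB}{\mathcal B}
\newcommand{\cR}{\mathcal R}
\newcommand{\cS}{\mathcal S}
\newcommand{\cH}{\mathcal H}

\begin{document}

\title{Poincar\'e inequalities and big bi-Lipschitz pieces}
\author{Claude}
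\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove that the quantitative decomposition theorem of P.~Jones holds on every complete Ahlfors $s$-regular metric space supporting a Poincar\'e inequality. If $f$ is a $1$-Lipschitz map from such a space into $\R^n$, or into any uniformly convex Banach space, then every ball $B$ of radius $r$ contains sets $E_1,\dots,E_N$, on each of which $f$ is $N$-bi-Lipschitz, such that
\[
\cH^s_\infty\big(f(B\setminus (E_1\cup\dots\cup E_N))\big)\le\varepsilon r^s .
\]
The number $N$ depends only on $\varepsilon$ and on the structural constants. For Euclidean targets a decomposition into countably many pieces, without bounds, was obtained by G.~C.~David and Kinneberg. As a consequence, a regular space of integer dimension $k$ with a Poincar\'e inequality is uniformly rectifiable exactly when its balls have big Lipschitz images in $\R^k$.

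The result is derived from a packing estimate for the cubes at which $f$ folds. We obtain it by the self-improving method of P\'erez and Rela, applied to a functional built from a family of minimization problems.
\end{abstract}

\maketitle

\section{Introduction and Main Results}

A Lipschitz map between Euclidean spaces whose image is large must be bi-Lipschitz on a large set. This principle, due to G.~David \cite{Da} and P.~Jones \cite{Jo}, is one of the basic tools of quantitative rectifiability and of the theory of singular integrals on surfaces. We recall it in the form given by Jones. The Hausdorff content of a set $A$ is $\cH^s_\infty(A)=\inf\sum_i(\diam A_i)^s$, the infimum being over all countable covers of $A$.

\begin{theorem}[\cite{Jo}]\label{thm:Jones}
Given $k,n$ and $\varepsilon>0$ there is $N$ with the following property. For every $1$-Lipschitz map $f:[0,1]^k\to\R^n$ there are sets $E_1,\dots,E_N$ such that $|f(x)-f(y)|\ge |x-y|/N$ for $x,y\in E_j$, and
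\[
\cH^k_\infty\Big(f\Big([0,1]^k\setminus\bigcup_jE_j\Big)\Big)\le\varepsilon .
\]
\end{theorem}

A decomposition into countably many pieces follows from Rademacher's theorem. What makes Theorem \ref{thm:Jones} useful is that $N$ does not depend on $f$.

The problem of deciding which metric spaces can replace the cube goes back to David, Heinonen and Semmes \cite{DS3,HS}. Uniform decompositions are known for uniformly rectifiable domains \cite{DS2}, for Euclidean domains and arbitrary metric targets \cite{Sc}, for maps between Carnot groups \cite{Me,Li}, and for maps between certain metric manifolds \cite{GCD}. Each of these results relies on a linear, algebraic or topological structure of the domain. Rademacher's theorem, on the other hand, was extended by Cheeger \cite{Ch} to all doubling spaces with a Poincar\'e inequality in the sense of Heinonen and Koskela \cite{HeK}. This points to the following class. Balls are closed, and we write
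\[
\Lip h(x)=\limsup_{y\to x}\frac{|h(y)-h(x)|}{d(x,y)} .
\]

\begin{definition}
A complete metric space $(X,d)$ with a Borel measure $\mu$ is an \emph{$s$-regular PI space} if there are constants $C_A,C_P,\lambda\ge1$ and $1\le p<\infty$ such that
\[
C_A^{-1}r^s\le\mu(B(x,r))\le C_Ar^s,\qquad x\in X,\quad 0<r\le\diam X,
\]
and, for every ball $B$ of radius $r$ and every Lipschitz function $h$,
\begin{equation}\label{eq:PI}
\fint_B|h-h_B|\,d\mu\le C_P\,r\left(\fint_{\lambda B}(\Lip h)^p\,d\mu\right)^{1/p}.
\end{equation}
We call $s,p,C_A,C_P,\lambda$ the \emph{data} of $X$.
\end{definition}

Besides Carnot groups and the manifolds of \cite{Se1}, this class contains fractal examples such as the spaces of Laakso \cite{La} and the carpets of \cite{MTW}. Semmes \cite{Se2} conjectured that nondegenerate Lipschitz maps on such spaces display bi-Lipschitz behaviour. The closest earlier work is that of G.~C.~David and Kinneberg \cite{DK}. They verified the conjecture at the level of tangent maps, and for Euclidean targets they obtained a decomposition into countably many bi-Lipschitz pieces. Their argument is infinitesimal, and it bounds neither the number of pieces nor their distortion. Azzam \cite{Az} drew a quantitative conclusion from the Poincar\'e inequality, namely the uniform rectifiability of $k$-regular subsets of $\R^n$ satisfying \eqref{eq:PI} with $p=k\ge2$, but there the space is embedded from the start. To our knowledge it has remained open whether Theorem \ref{thm:Jones} holds on regular PI spaces, even for maps into $\R^s$ with $s$ an integer.

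\subsection{Uniform bi-Lipschitz decompositions}

Our main result gives a positive answer. A real Banach space $Y$ is \emph{uniformly convex} if its modulus of convexity
\[
\delta_Y(\theta)=\inf\big\{1-\tfrac12\|y+y'\|:\ \|y\|=\|y'\|=1,\ \|y-y'\|\ge\theta\big\}
\]
is positive for $0<\theta\le 2$.

\begin{theorem}\label{thm:main}
Let $X$ be an $s$-regular PI space, let $Y$ be a uniformly convex Banach space and let $\varepsilon>0$. There is $N$, depending only on $\varepsilon$, on the data of $X$ and on $\delta_Y$, with the following property. For every $1$-Lipschitz map $f:X\to Y$ and every ball $B_0$ of radius $r_0\le\diam X$ there are closed sets $E_1,\dots,E_N\subset B_0$ such that
\[
\|f(x)-f(y)\|\ge\frac1N\,d(x,y),\qquad x,y\in E_j,\quad j=1,\dots,N,
\]
and
\[
\cH^s_\infty\Big(f\Big(B_0\setminus\bigcup_jE_j\Big)\Big)\le\varepsilon r_0^s .
\]
\end{theorem}

\begin{remark}
For $Y=\R^n$ the number $N$ is independent of $n$. The theorem covers $L^q$ for $1<q<\infty$ and, after renorming \cite{En}, all superreflexive targets. It also applies to maps defined on a subset of $X$, since these extend to $X$ with a controlled Lipschitz constant \cite{LN}. No relation between $p$ and $s$ is assumed.
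\end{remark}

\begin{remark}
Some hypothesis is needed on each side. Binary expansion maps the $1$-regular Cantor set $\{0,1\}^{\mathbb N}$ onto $[0,1]$, and it is Lipschitz but not bi-Lipschitz on any set of positive measure. So \eqref{eq:PI} cannot be omitted. The example of Le Donne, Li and Rajala \cite{LLR} shows that the conclusion fails when $X$ is the Heisenberg group and $Y=\ell^\infty$. We do not know whether superreflexivity is necessary. The nonlinear targets allowed in \cite{Sc,Me,Li,GCD} for special domains are not covered by our theorem.
\end{remark}

\subsection{Big images and uniform rectifiability}

Theorem \ref{thm:main} yields a criterion for uniform rectifiability that requires neither an ambient space, as in \cite{Az}, nor a manifold structure, as in \cite{GCD}.

\begin{corollary}\label{cor:UR}
Let $k$ be an integer and let $X$ be a $k$-regular PI space. The following are equivalent, with constants depending only on each other and on the data.
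\begin{enumerate}
\item There is $\theta>0$ such that for every ball $B$ of radius $r\le\diam X$ some $1$-Lipschitz map $f:X\to\R^k$ satisfies $|f(B)|\ge\theta r^k$.
\item There is $N$ such that every ball of radius $r\le\diam X$ contains a closed set $E$ with $\mu(E)\ge r^k/N$ that is $N$-bi-Lipschitz equivalent to a subset of $\R^k$.
\end{enumerate}
\end{corollary}

\subsection{Folded cubes and the self-improving method}

We use a system of dyadic cubes on $X$, described in Section \ref{sec:prelim}. A cube $Q$ has a sidelength $\ell(Q)$, a central ball $B_Q\subset Q$ and a family of subcubes $\cD(Q)$. Consecutive sidelengths have ratio $\varrho\le1/2$. Throughout the paper
\[
k=\lceil s\rceil ,
\]
and we assume that $p\ge2$, as we may by H\"older's inequality.

\begin{definition}
A cube $R$ is \emph{$\Lambda$-folded} for a map $\varphi$ from $X$ into a normed space if there are $x_R\in R$ and $y_R\in X$ with
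\[
\Lambda\ell(R)\le d(x_R,y_R)\le\Lambda\ell(R)/\varrho,\qquad \|\varphi(x_R)-\varphi(y_R)\|\le\ell(R).
\]
\end{definition}

\begin{definition}
Let $\varphi:X\to\R^n$ be $1$-Lipschitz. For a cube $Q$ and $\xi\in\R^n$ put
\begin{equation}\label{eq:F}
F_Q(\xi)=\inf_u\fint_Q\left(\big(\Lip(\xi\cdot\varphi+u)\big)^p+\frac{|u|^p}{\ell(Q)^p}\right)d\mu,
\end{equation}
where $u$ runs over the Lipschitz functions on $X$ whose closed support lies in $Q$. The cube is \emph{$b$-nondegenerate} if $F_Q(\xi)\ge b|\xi|^p$ for all $\xi$ in some $k$-dimensional subspace of $\R^n$.
\end{definition}

The core of the paper is the next estimate.

\begin{theorem}\label{thm:packing}
Let $X$ be an $s$-regular PI space, $n\ge1$ and $0<b\le1$. There are $\Lambda\ge20$ and $C$, depending only on $n$, $b$ and the data, such that the following holds. Let $\varphi:X\to\R^n$ be $1$-Lipschitz, let $Q_0$ be a cube and let $\cB\subset\cD(Q_0)$ consist of cubes that are $\Lambda$-folded for $\varphi$. Suppose that $Q\in\cD(Q_0)$ is $b$-nondegenerate whenever $\frac12B_Q$ contains a member of $\cB\cap\cD(Q)$. Then
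\[
\sum_{R\in\cB}\mu(R)\le C\mu(Q_0).
\]
\end{theorem}

Its proof follows the scheme by which P\'erez and Rela \cite{PR}, building on an argument of Journ\'e \cite{Jou}, obtained their self-improving theorem for generalized Poincar\'e inequalities. One divides the quantity to be estimated by a functional $a(Q)$ and takes the supremum $\Theta$ over all cubes. One then stops at a large level $L$. If the sum of $a(P)\mu(P)$ over the stopping cubes is at most a fixed fraction of $a(Q)\mu(Q)$, the resulting inequality for $\Theta$ can be absorbed. In \cite{PR} this gain is a hypothesis, called preservation of smallness.

Here the quantity to be estimated is the number of folded cubes. No functional is given in advance, and most of the work goes into proving that
\begin{equation}\label{eq:a}
a(Q)=2-\fint_{|\xi|\le1}F_Q(\xi)^2\,d\xi
\end{equation}
has the required gain.

Several other ingredients are borrowed. Subadditive energies like \eqref{eq:F} are standard in homogenization \cite{DM,AS}, and comparison with energy minimizers is central in \cite{Ch}. Lemma \ref{lem:constancy} is a version of Allard's strong constancy lemma \cite{Al}, which we prove by the argument of De Philippis and Rindler \cite{DR}. The scale function \eqref{eq:t} is of the kind used in \cite{DS1}. The idea that each fold uses up overlap in the image goes back to \cite{Da}, and the final coding argument is that of \cite{Jo}.

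\subsection{Outline}

Section \ref{sec:prelim} fixes notation and gathers auxiliary facts. Section \ref{sec:a} studies the functional \eqref{eq:a}, and Section \ref{sec:gain} establishes its gain and proves Theorem \ref{thm:packing}. In Section \ref{sec:Banach} we reduce uniformly convex targets to finite dimensions. Theorem \ref{thm:main} and Corollary \ref{cor:UR} are proved in Section \ref{sec:main}. The constancy lemma is proved in the appendix.

\section{Preliminaries and auxiliary results}\label{sec:prelim}

From now on $X$ is an $s$-regular PI space. By \cite{Chr} and \cite[Theorem 2.2]{HyK} there are $\varrho,c_0\in(0,1/2]$, depending only on the data, and a sequence of nested Borel partitions of $X$, indexed by $j\in\mathbb Z$, with the following properties. A member $Q$ of the $j$-th partition, called a cube of generation $j$, has a sidelength $\ell(Q)$ equal to a fixed multiple of $\varrho^j$ and a centre $z_Q$, and
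\[
\diam Q\le\ell(Q),\qquad 2\lambda B_Q\subset Q,\quad\text{where } B_Q=B(z_Q,c_0\ell(Q)).
\]
Cubes of different generations are regarded as different even if they agree as sets. The family $\cD(Q)$ consists of $Q$ and its descendants, and the latter are called proper subcubes. We only use cubes with $\ell(Q)\le\diam X$, so that $\mu(Q)\approx\ell(Q)^s$.

These cubes have thin boundaries: for $0<\tau\le1$,
\begin{equation}\label{eq:thin}
\mu\{x\in Q:\dist(x,X\setminus Q)\le\tau\ell(Q)\}\le C\tau^{c}\mu(Q).
\end{equation}
Indeed, fix $m$ with $\varrho^m\le c_0/2$. If $P\in\cD(Q)$ and $c_0\ell(P)/2>\tau\ell(Q)$, then the cube $m$ generations below $P$ that contains $z_P$ misses the set in \eqref{eq:thin} and carries a fixed proportion of $\mu(P)$. Iterating in steps of $m$ generations gives the estimate.

At each point, $h\mapsto\Lip h(x)$ is a seminorm that depends only on the germ of $h$ at $x$. We need one consequence of Cheeger's differentiation theorem, and only in Section \ref{sec:Banach}.

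\begin{theorem}[\cite{Ch}, see also \cite{Ke}]\label{thm:Cheeger}
There is $N_0$, depending only on the data, such that for any Lipschitz functions $h_1,\dots,h_j$ and almost every $x$, the seminorm $c\mapsto\Lip(\sum_ic_ih_i)(x)$ vanishes on a subspace of $\R^j$ of codimension at most $N_0$.
\end{theorem}

Apart from this, the Poincar\'e inequality enters only through the following lemma.

\begin{lemma}\label{lem:lower}
For every $\alpha>0$ there is $c_\alpha\in(0,1]$, depending only on $\alpha$ and the data, with the following property. If $h$ is $1$-Lipschitz and $|h(y)-h(y')|\ge\alpha\ell(Q)$ for some $y,y'\in B_Q$, then for every Lipschitz function $u$,
\[
\fint_Q\left(\big(\Lip(h+u)\big)^p+\frac{|u|^p}{\ell(Q)^p}\right)d\mu\ge c_\alpha .
\]
\end{lemma}

\begin{proof}
Write $\ell=\ell(Q)$ and let $m$ be the mean of $h+u$ on $2B_Q$. The hypothesis forces $\alpha\le2c_0$, so the balls of radius $\alpha\ell/4$ about $y$ and $y'$ lie in $2B_Q$. On one of them $|h-m|\ge\alpha\ell/4$. Hence
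\[
c\,\alpha^{s+1}\ell\le\fint_{2B_Q}|h-m|\,d\mu\le\fint_{2B_Q}|h+u-m|\,d\mu+\fint_{2B_Q}|u|\,d\mu .
\]
Apply \eqref{eq:PI} to the first term and H\"older's inequality to the second, and use that $2\lambda B_Q\subset Q$ and $\mu(B_Q)\approx\mu(Q)$.
\end{proof}

The last auxiliary result concerns nonnegative functions on $\R^k$ that are almost constant in a very weak sense. It is proved in Section \ref{sec:appendix}.

\begin{lemma}\label{lem:constancy}
Given $A\ge1$ and $\sigma>0$ there is $\delta=\delta(k,A,\sigma)>0$ with the following properties. Let $D\subset\R^k$ be a ball of radius $1$ and let $0\le w\in L^1(\R^k)$ satisfy $\int_{4D}w\le A$.
\begin{enumerate}
\item Suppose that $w$ vanishes outside $4D$ and that
\begin{equation}\label{eq:weakBV}
\Big|\int w\,\nabla\psi\Big|\le\delta\|\nabla\psi\|_\infty+A\|\psi\|_\infty,\qquad\psi\in C_c^\infty(\R^k).
\end{equation}
Then $\int_\Omega w\le\sigma$ whenever $|\Omega|\le\delta$.
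\item Suppose that $|\int w\,\nabla\psi|\le\delta\|\nabla\psi\|_\infty$ for all smooth $\psi$ supported in $4D$. Then $\int_{3D}|w-w_{3D}|\le\sigma$.
\end{enumerate}
\end{lemma}

\section{The functional \texorpdfstring{$a$}{a}}\label{sec:a}

In this section and the next, $\varphi:X\to\R^n$ is $1$-Lipschitz, and $C,c$ denote positive constants depending only on $n$, $b$ and the data. We write $\|F\|^2=\fint_{|\xi|\le1}F(\xi)^2\,d\xi$.

The integrand in \eqref{eq:F} is jointly convex and $p$-homogeneous in $(\xi,u)$, so $F_Q$ is convex and $p$-homogeneous. The choice $u=0$ gives $0\le F_Q(\xi)\le|\xi|^p$. In particular $a(Q)=2-\|F_Q\|^2$ lies in $[1,2]$.

\begin{lemma}\label{lem:deficit}
For every finite disjoint family $\cF\subset\cD(Q)$,
\[
\mu\Big(Q\setminus\bigcup\cF\Big)+\sum_{P\in\cF}\|F_P-F_Q\|^2\mu(P)\le a(Q)\mu(Q)-\sum_{P\in\cF}a(P)\mu(P).
\]
\end{lemma}

\begin{proof}
Complete $\cF$ to a finite partition $\mathcal P\subset\cD(Q)$ of $Q$. If $u_P$ is admissible in \eqref{eq:F} for each $P\in\mathcal P$, then $\sum_Pu_P$ is admissible for $Q$. Since the supports are closed, this sum agrees with $u_P$ near each point of $P$. As $\ell(P)\le\ell(Q)$, we get
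\[
F_Q(\xi)\mu(Q)\le\sum_{P\in\mathcal P}F_P(\xi)\mu(P).
\]
Expanding the square and using this inequality in the cross term,
\begin{align*}
\sum_{P\in\mathcal P}\|F_P-F_Q\|^2\mu(P)&\le\sum_{P\in\mathcal P}\|F_P\|^2\mu(P)-\|F_Q\|^2\mu(Q)\\
&=a(Q)\mu(Q)-\sum_{P\in\mathcal P}a(P)\mu(P).
\end{align*}
It remains to use $a(P)\ge1$ for $P\in\mathcal P\setminus\cF$.
\end{proof}

When the left side in Lemma \ref{lem:deficit} is small, we obtain a substitute for the Euclidean fact that the gradient of a compactly supported function has integral zero.

\begin{lemma}\label{lem:key}
Suppose that $F_Q(\xi)\ge b|\xi|^p$ on a subspace $V\subset\R^n$. Let $0<\gamma\le1$, and let $\cF$ be a finite disjoint family of proper subcubes of $Q$ with
\begin{equation}\label{eq:saturated}
\mu\Big(Q\setminus\bigcup\cF\Big)+\sum_{P\in\cF}\|F_P-F_Q\|^2\mu(P)\le2\gamma^4\mu(Q).
\end{equation}
Let $u$ be Lipschitz, with $\supp u\subset Q$, $|u|\le\ell(Q)$ and $\Lip u\le3$. Let $e\ge0$, and suppose that for each $P\in\cF$ there is $\eta_P\in V$ with $|\eta_P|\le1$ and $\Lip(u-\eta_P\cdot\varphi)\le e$ on $P$. Then
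\[
\Big|\sum_{P\in\cF}\mu(P)\eta_P\Big|\le C(e+\gamma)\mu(Q).
\]
\end{lemma}

\begin{proof}
We may assume $e\le4$. Put $m_P=\mu(P)/\mu(Q)$ and $v=\sum_Pm_P\eta_P$.

Fix $|\xi|\le2$. For $P\in\cF$ take $u_P$ almost optimal for $F_P(\xi+\gamma\eta_P)$, and let $h_P=\Lip((\xi+\gamma\eta_P)\cdot\varphi+u_P)$. We test $F_Q(\xi)$ with $\gamma u+\sum_Pu_P$. On $P$ we have
\[
\big(\Lip(\xi\cdot\varphi+\gamma u+u_P)\big)^p\le(h_P+\gamma e)^p\le h_P^p+C\gamma e(1+h_P^p).
\]
Since $\ell(P)\le\ell(Q)/2$ and $p\ge2$, we also have
\[
\frac{|\gamma u+u_P|^p}{\ell(Q)^p}\le\frac{|u_P|^p}{\ell(P)^p}+C\gamma^2 .
\]
On $Q\setminus\bigcup\cF$ the integrand is bounded by $C$. Integrating, and using \eqref{eq:saturated} and $F_P(\xi+\gamma\eta_P)\le3^p$, we find
\begin{equation}\label{eq:variation}
F_Q(\xi)\le\sum_Pm_PF_P(\xi+\gamma\eta_P)+C(\gamma e+\gamma^2),\qquad|\xi|\le2 .
\end{equation}

Let a tilde denote convolution with a fixed smooth, even probability density supported in the ball $\{|\xi|^p\le b/2\}$. On $\{|\xi|\le2\}$ the function $\widetilde F_Q$ has second derivatives bounded by $C$, and by homogeneity $|\widetilde F_P-\widetilde F_Q|\le C\|F_P-F_Q\|$ there. Moreover $\sum_Pm_P\|F_P-F_Q\|\le2\gamma^2$, by \eqref{eq:saturated} and the Cauchy--Schwarz inequality. Convolving \eqref{eq:variation} and applying Taylor's formula, we get for $|\xi|=1$
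\begin{align*}
\widetilde F_Q(\xi)&\le\sum_Pm_P\widetilde F_Q(\xi+\gamma\eta_P)+C(\gamma e+\gamma^2)\\
&\le\widetilde F_Q(\xi)+\gamma\nabla\widetilde F_Q(\xi)\cdot v+C(\gamma e+\gamma^2).
\end{align*}
If $v\ne0$ we choose $\xi=-v/|v|\in V$, and obtain $|v|\,\nabla\widetilde F_Q(\xi)\cdot\xi\le C(e+\gamma)$. Finally, convexity and Jensen's inequality give
\[
\nabla\widetilde F_Q(\xi)\cdot\xi\ge\widetilde F_Q(\xi)-\widetilde F_Q(0)\ge F_Q(\xi)-\frac b2\ge\frac b2 .\qedhere
\]
\end{proof}

\section{The proof of Theorem \ref{thm:packing}}\label{sec:gain}

The following proposition takes the place of the smallness preservation condition of \cite{PR}.

\begin{proposition}\label{pro:gain}
There are $\Lambda\ge20$, $\kappa\in(0,1)$ and positive integers $L,K$, depending only on $n$, $b$ and the data, with the following property. Let $Q$ be $b$-nondegenerate. Let $\{Q_i\}\subset\cD(Q)$ be a finite disjoint family such that each $Q_i$ is a subcube of at least $L$ different $\Lambda$-folded members of $\cD(Q)$. Let $\cF$ consist of all cubes lying exactly $K$ generations below some $Q_i$. Then
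\begin{equation}\label{eq:gain}
\sum_{P\in\cF}a(P)\mu(P)\le(a(Q)-\kappa)\mu(Q).
\end{equation}
\end{proposition}

\begin{proof}
Dividing $d$ and $\varphi$ by $\ell(Q)$ and $\mu$ by $\ell(Q)^s$, we may assume $\ell(Q)=1$. We will choose parameters in the order
\[
\sigma,\quad\delta_1,\quad M,\quad\Lambda,\quad\ell_0,\quad\delta_2,\quad\gamma,\quad K,\quad L,
\]
and set $\kappa=\gamma^4$. The constants $C,c$ do not depend on these choices. In particular $\gamma$ may be taken small in terms of all the parameters that precede it.

Suppose that \eqref{eq:gain} fails. By Lemma \ref{lem:deficit},
\begin{equation}\label{eq:fail}
\mu\Big(Q\setminus\bigcup_iQ_i\Big)+\sum_{P\in\cF}\|F_P-F_Q\|^2\mu(P)\le\gamma^4\mu(Q).
\end{equation}
Let $V$ be a $k$-dimensional subspace on which $F_Q(\xi)\ge b|\xi|^p$. We identify it with $\R^k$, and let $g:X\to\R^k$ be the orthogonal projection of $\varphi$ onto $V$.

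\medskip
\noindent\textbf{Step 1: regularized image measures.} Define
\begin{equation}\label{eq:t}
t(x)=\gamma\min_i\big(\ell(Q_i)+\dist(x,Q_i)\big).
\end{equation}
This function is positive and $\gamma$-Lipschitz, and
\begin{equation}\label{eq:tupper}
t\le2\gamma\ell(R)\ \text{ on }R,\quad\text{if some $Q_i$ belongs to }\cD(R).
\end{equation}
On $Q_i$ we have $t(x)\ge\gamma\min\{\ell(Q_i),\dist(x,X\setminus Q_i)\}$. Put
\[
\cF'=\{P\in\cF:\ \ell(P)\le\gamma\inf_Pt\}.
\]
If $\varrho^K\le\gamma^2$, a cube of $\cF\setminus\cF'$ inside $Q_i$ lies within distance $2\gamma^{-2}\varrho^K\ell(Q_i)$ of $X\setminus Q_i$. By \eqref{eq:thin} we can choose $K$, in terms of $\gamma$, so that these cubes have total measure at most $\gamma^4\mu(Q)$. Then $\cF'$ satisfies \eqref{eq:saturated}.

Fix a smooth radial probability density $\omega$ supported in the unit ball of $\R^k$, and write $\omega_t(y)=t^{-k}\omega(y/t)$. For a function $\psi$ on $\R^k$ and a Lipschitz function $\chi:X\to[0,1]$ supported in $Q$, set
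\begin{align*}
T\psi(x)&=\int_{\R^k}\omega_{t(x)}(y-g(x))\,\psi(y)\,dy,\\
w[\chi](y)&=\int_X\omega_{t(x)}(y-g(x))\,\chi(x)\,d\mu(x).
\end{align*}
Thus $\int w[\chi]\,\psi\,dy=\int\chi\,T\psi\,d\mu$, and $w[\chi]$ is obtained by spreading the mass of $\chi\mu$ at $x$ over the ball $B(g(x),t(x))$.

\smallskip
\noindent\textbf{Claim.} \emph{Let $\chi_j:X\to[0,1]$ be finitely many functions with disjoint supports in $Q$, and let $\psi_j\in C_c^\infty(\R^k)$. Suppose that for some $r_j\in(0,1]$ the function $\chi_j$ is $1/r_j$-Lipschitz, $t\le r_j$ on $\supp\chi_j$, $\|\psi_j\|_\infty\le r_j$ and $\|\nabla\psi_j\|_\infty\le1$. Then}
\begin{equation}\label{eq:claim}
\Big|\sum_j\int w[\chi_j]\,\nabla\psi_j\Big|\le C(e+\gamma),\qquad e=\max_j\sup_X\big(|T\psi_j|\Lip\chi_j\big).
\end{equation}

To prove it, put $u=\sum_j\chi_jT\psi_j$ and $\Phi=\sum_j\chi_jT(\nabla\psi_j)$. Then $|u|\le1$, $|\Phi|\le1$ and $e\le1$. We have $T\psi_j=U_j(g,t)$, where $U_j(y,t)=\int\psi_j(y+tz)\omega(z)\,dz$. This function is smooth, $|\partial_tU_j|\le1$, and $\nabla_yU_j(g,t)=T(\nabla\psi_j)$. Near any point at most one $\chi_j$ is nonzero, so the chain and product rules give
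\begin{equation}\label{eq:chain}
\Lip(u-\eta\cdot g)(x)\le|\Phi(x)-\eta|+\gamma+e,\qquad x\in X,\quad\eta\in\R^k .
\end{equation}
In particular $\Lip u\le3$.

Let $P\in\cF'$. The derivatives of $\nabla_yU_j=\nabla\psi_j*\omega_t$ in $(y,t)$ are bounded by $C/t$, so $T(\nabla\psi_j)$ oscillates by at most $C\gamma$ on $P$. If $P$ meets $\supp\chi_j$ then $\ell(P)\le\gamma r_j$, so $\chi_j$ oscillates by at most $\gamma$ on $P$. At most two indices contribute to $\Phi(x)-\Phi(x')$, and therefore $\Phi$ oscillates by at most $C\gamma$ on $P$.

Take $\eta_P=\fint_P\Phi\,d\mu\in V$, and note that $\eta_P\cdot g=\eta_P\cdot\varphi$. By \eqref{eq:chain}, Lemma \ref{lem:key} applies to $\cF'$ with $e+C\gamma$ in place of $e$. It bounds the integral of $\Phi$ over $\bigcup\cF'$ by $C(e+\gamma)$. The rest of $Q$ has measure at most $C\gamma^4$, and the sum in \eqref{eq:claim} equals $\int_Q\Phi\,d\mu$. The Claim follows.

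\medskip
\noindent\textbf{Step 2: the image measure does not concentrate.} Let $\chi_0:X\to[0,1]$ be $1/c_0$-Lipschitz, equal to $1$ on $B_Q$ and supported in $2B_Q$. Put $w=w[\chi_0]$. By \eqref{eq:tupper} we have $t\le2\gamma\le c_0$ on $Q$, and so $w$ is supported in $B(g(z_Q),2)$. We apply the Claim to the single function $\chi_0$, with $r=c_0$, and to $\psi/(\|\nabla\psi\|_\infty+\|\psi\|_\infty/c_0)$. For some $C_1\ge1$, depending only on $n$, $b$ and the data, this gives
\[
\int w\le C_1,\qquad\Big|\int w\,\nabla\psi\Big|\le C_1\gamma\|\nabla\psi\|_\infty+C_1\|\psi\|_\infty,\quad\psi\in C_c^\infty(\R^k).
\]
Choose $\sigma>0$, depending only on the data, with $\mu(\frac12B_Q)\ge4\sigma$. Let $\delta_1=\delta(k,C_1,\sigma)$. If $C_1\gamma\le\delta_1$, Lemma \ref{lem:constancy}(1) yields
\begin{equation}\label{eq:nonconc}
\int_\Omega w\le\sigma\qquad\text{whenever }|\Omega|\le\delta_1 .
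\end{equation}

\medskip
\noindent\textbf{Step 3: heavy cubes.} Let $\cR$ be the finite family of $\Lambda$-folded cubes $R\in\cD(Q)$ that have some $Q_i$ as a subcube, meet $\frac12B_Q$, and satisfy $\ell(R)\le\ell_0$. For $R\in\cR$ put
\[
\widehat B_R=B(x_R,2\Lambda\ell(R)/\varrho)\subset X,\qquad D_R=B(g(x_R),\ell(R))\subset\R^k .
\]
We require $\ell_0\le c_0\varrho/(6\Lambda)$ and $\gamma\le\varrho/(4\Lambda)$. By \eqref{eq:tupper} and the Lipschitz bound for $t$,
\begin{equation}\label{eq:BR}
R\subset\widehat B_R\subset B_Q,\qquad t\le\ell(R)\ \text{ on }\widehat B_R .
\end{equation}

Call $R\in\cR$ \emph{heavy} if $\int_{7D_R}w>M\ell(R)^k$, and \emph{light} otherwise. Let $\Omega$ be the union of the balls $7D_R$ over the heavy cubes. The Vitali covering lemma gives $|\Omega|\le C/M$, and we fix $M\ge1$ so that $C/M\le\delta_1$. If $x$ lies in a heavy cube $R$, then $\chi_0(x)=1$ and $B(g(x),t(x))\subset2D_R\subset\Omega$. Hence, by \eqref{eq:nonconc},
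\begin{equation}\label{eq:heavy}
\mu\Big(\bigcup_{R\text{ heavy}}R\Big)\le\int_\Omega w\le\sigma .
\end{equation}
For the same reason $\int_{7D_R}w\ge\mu(R)\ge c\,\ell(R)^s$ for every $R\in\cR$. If $s<k$ we can therefore take $\ell_0$ so small that there are no light cubes. Steps 4 and 5 concern only light cubes, so in them we assume $s=k$.

\medskip
\noindent\textbf{Step 4: two sheets over a light cube.} Fix an integer $m_0>C_AM$ and set $\Lambda=20m_0$. Let $R$ be light and write $\ell=\ell(R)$. Consider the annuli
\[
\{z\in X:\ 4j\ell\le d(z,x_R)\le(4j+1)\ell\},\qquad j=1,\dots,m_0 .
\]
One of them misses $g^{-1}(5D_R)$. Otherwise, choosing a point of this set in each annulus, we would obtain $m_0$ disjoint balls of radius $\ell$ inside $\widehat B_R\cap g^{-1}(6D_R)$. By \eqref{eq:BR} this would give $\int_{7D_R}w\ge m_0\ell^k/C_A>M\ell^k$.

With $j$ the index of such an annulus, put
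\[
\chi_R^1=\min\big\{1,\ (4j+1-d(\cdot,x_R)/\ell)_+\big\}.
\]
The same construction about $y_R$ gives $\chi_R^2$. Both functions are $1/\ell$-Lipschitz. They equal $1$ on $B(x_R,\ell)$ and $B(y_R,\ell)$ respectively, and
\begin{equation}\label{eq:supports}
\supp\chi_R^1\subset B(x_R,\Lambda\ell/4),\qquad\supp\chi_R^2\subset B(y_R,\Lambda\ell/4).
\end{equation}
These supports lie in $\widehat B_R$. At a point where $\Lip\chi_R^\iota\ne0$ the value of $g$ is outside $5D_R$. Hence
\begin{equation}\label{eq:noerror}
|T\psi|\Lip\chi_R^\iota=0\ \text{ on }X,\qquad\text{if }\supp\psi\subset4D_R,\quad\iota=1,2.
\end{equation}

Let $w_R^\iota=w[\chi_R^\iota]$. Since $w_R^\iota\le w$, its integral over $4D_R$ is at most $M\ell^k$. Since $R$ is folded, $g$ maps both $B(x_R,\ell)$ and $B(y_R,\ell)$ into $2D_R$, so $\int_{3D_R}w_R^\iota\ge\ell^k/C_A$. Writing $v_k=|B(0,3)|$, we conclude that the mean of $w_R^\iota$ on $3D_R$ is at least $2c_1$, where $c_1=1/(2C_Av_k)$.

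Let $\delta_2=\delta(k,M,c_1v_k/4)$. Call the light cube $R$ \emph{stable} if
\[
\Big|\int w_R^\iota\,\nabla\psi\Big|\le\delta_2\,\ell(R)^k\|\nabla\psi\|_\infty
\]
for $\iota=1,2$ and all smooth $\psi$ supported in $4D_R$, and \emph{unstable} otherwise. For each unstable $R$ there are $\iota$, a coordinate $m$ and a smooth $\psi_R$ supported in $4D_R$ such that
\[
\|\nabla\psi_R\|_\infty=\frac14,\qquad\int w_R^\iota\,\partial_m\psi_R\ge\frac{\delta_2}{4k}\ell(R)^k .
\]
Note that $\|\psi_R\|_\infty\le\ell(R)$. Select unstable cubes whose balls $\widehat B_R$ are disjoint and whose balls $3\widehat B_R$ cover all the unstable cubes. For each $m$ apply the Claim, with $r=\ell(R)$, to the selected cubes having that coordinate. By \eqref{eq:noerror} we have $e=0$. The $m$-th components in \eqref{eq:claim} then show that the sum of $\ell(R)^k$ over the selected cubes is at most $C\gamma/\delta_2$. For $\gamma$ small enough,
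\begin{equation}\label{eq:unstable}
\mu\Big(\bigcup_{R\text{ unstable}}R\Big)\le C\Lambda^k\gamma/\delta_2\le\sigma .
\end{equation}

\medskip
\noindent\textbf{Step 5: counting the stable cubes.} Let $R$ be stable. Lemma \ref{lem:constancy}(2), after a dilation by $\ell(R)$, and Chebyshev's inequality show that each of the sets $\{w_R^1<c_1\}$ and $\{w_R^2<c_1\}$ occupies at most a quarter of $3D_R$. The same holds for $\{w>4M/v_k\}$, because $R$ is light. Therefore
\begin{equation}\label{eq:overlap}
\int_{\{w\le4M/v_k\}}w_R^1\,w_R^2\ge\frac{c_1^2}{4}|3D_R|\ge c\,\mu(R).
\end{equation}

If $\chi_R^1(z)\chi_R^2(z')\ne0$, then \eqref{eq:supports} gives
\[
\Lambda\ell(R)/2\le d(z,z')\le2\Lambda\ell(R)/\varrho,\qquad R\subset B(z,\Lambda\ell(R)).
\]
For fixed $z,z'$ this leaves at most $C$ generations, and at most $C\Lambda^k$ cubes in each. Since $\chi_0=1$ on every $\widehat B_R$, it follows that
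\[
\sum_{R\text{ stable}}\chi_R^1(z)\chi_R^2(z')\le C\Lambda^k\chi_0(z)\chi_0(z').
\]
Integrating in $z$ and $z'$ against the kernels that define $w[\,\cdot\,]$, we get the pointwise bound $\sum_Rw_R^1w_R^2\le C\Lambda^kw^2$. Together with \eqref{eq:overlap} this yields
\begin{equation}\label{eq:count}
\sum_{R\text{ stable}}\mu(R)\le C\Lambda^k\int_{\{w\le4M/v_k\}}w^2\le C\Lambda^kM .
\end{equation}

\medskip
\noindent\textbf{Step 6: conclusion.} Estimates \eqref{eq:unstable} and \eqref{eq:count} hold trivially when $s<k$. Let $Z$ be the set of points of $\frac12B_Q\cap\bigcup_iQ_i$ that lie in no heavy or unstable cube. We may assume $\gamma^4\mu(Q)\le\sigma$, and then \eqref{eq:fail}, \eqref{eq:heavy} and \eqref{eq:unstable} give $\mu(Z)\ge\sigma$.

Let $L_0$ be the number of generations with sidelength in $(\ell_0,1]$. By hypothesis each point of $Z$ lies in at least $L-L_0$ members of $\cR$, and these are all stable. So \eqref{eq:count} implies $(L-L_0)\sigma\le C\Lambda^kM$. This is a contradiction once $L$ is chosen large enough.
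\end{proof}

We can now run the absorption argument of \cite{PR}.

\begin{proof}[Proof of Theorem \ref{thm:packing}]
Take $\Lambda,\kappa,L,K$ from Proposition \ref{pro:gain}. The proposition remains true if $L$ is increased or $\kappa$ is decreased. We may thus assume that $\varrho^{L-1}\le c_0/4$ and that $\mu(\frac14B_Q)\ge\kappa\mu(Q)$ for all cubes. The hypothesis passes to subfamilies, so we may also assume that $\cB$ is finite. Put
\[
\Sigma(Q)=\sum_{R\in\cB\cap\cD(Q)}\mu(R),\qquad\Theta=\sup_{Q\in\cD(Q_0)}\frac{\Sigma(Q)}{a(Q)\mu(Q)} .
\]
Then $\Theta\le\#\cB<\infty$.

Fix $Q\in\cD(Q_0)$. The \emph{level} of $R\in\cB\cap\cD(Q)$ is the number of members of $\cB\cap\cD(Q)$ of which $R$ is a subcube, including $R$ itself. Cubes of the same level are disjoint. Let $\{Q_i\}$ be the cubes of level $L$, and let $\cF$ consist of the cubes lying $K$ generations below them.

We check that \eqref{eq:gain} holds. If $Q$ is $b$-nondegenerate, this is Proposition \ref{pro:gain}. Otherwise no $Q_i$ is contained in $\frac12B_Q$. As $\ell(Q_i)\le c_0\ell(Q)/4$, no $Q_i$ meets $\frac14B_Q$, and \eqref{eq:gain} follows from Lemma \ref{lem:deficit}.

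The cubes of level at most $L$ contribute at most $L\mu(Q)$ to $\Sigma(Q)$. Those lying fewer than $K$ generations below some $Q_i$ contribute at most $K\mu(Q)$. All the others are subcubes of members of $\cF$. Since $a(Q)\le2$, we obtain
\begin{align*}
\Sigma(Q)&\le(L+K)\mu(Q)+\Theta\sum_{P\in\cF}a(P)\mu(P)\\
&\le(L+K)\mu(Q)+\Theta\Big(1-\frac\kappa2\Big)a(Q)\mu(Q).
\end{align*}
Dividing by $a(Q)\mu(Q)$ and taking the supremum gives
\[
\Theta\le L+K+\Big(1-\frac\kappa2\Big)\Theta .
\]
Hence $\Theta\le2(L+K)/\kappa$, and $\Sigma(Q_0)\le2\Theta\mu(Q_0)$ is the desired estimate.
\end{proof}

\section{Uniformly convex targets}\label{sec:Banach}

Let $Y$ be uniformly convex and let $f:X\to Y$ be $1$-Lipschitz. Given $\alpha>0$ and a finite-dimensional subspace $W\subset Y$, we say that a cube $Q$ is \emph{$(W,\alpha)$-flat} if
\[
\dist(f(y)-f(y'),W)\le\alpha\ell(Q),\qquad y,y'\in B_Q .
\]

\begin{lemma}\label{lem:corona}
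For every $\alpha>0$ there is $J$, depending only on $\alpha$, $\delta_Y$ and the data, with the following property. For every cube $Q_*$ there are a family $\cS\subset\cD(Q_*)$ containing $Q_*$ and subspaces $W_S\subset Y$, $S\in\cS$, of dimension at most $2^J$, such that:
\begin{enumerate}
\item $\sum_{S\in\cS}\mu(S)\le2J\mu(Q_*)$;
\item every $Q\in\cD(Q_*)\setminus\cS$ is $(W_S,\alpha)$-flat, where $S$ is its nearest ancestor in $\cS$.
\end{enumerate}
\end{lemma}

\begin{proof}
We begin with a classical estimate. Since $Y$ is reflexive, each nonzero $\zeta\in Y^*$ attains its norm at a unit vector $y_\zeta$. Put $y_0=0$. Let $0<\theta<1$ and $C_\theta=1+1/(2\delta_Y(\theta))$. If $\xi\in Y^*$ has norm one and $\xi(y_\zeta)=0$, then
\begin{equation}\label{eq:smooth}
\|\zeta\pm\xi\|\le\max\{\|\zeta\|+\theta,\ C_\theta\}.
\end{equation}
This is clear if $\|\zeta\|\le C_\theta-1$. Otherwise let $y$ be a unit vector. If $\|y-y_\zeta\|<\theta$, then $|\xi(y)|\le\theta$. If not, then
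\[
\zeta(y)=\zeta(y+y_\zeta)-\|\zeta\|\le(1-2\delta_Y(\theta))\|\zeta\|\le\|\zeta\|-1 .
\]
In both cases $(\zeta\pm\xi)(y)\le\|\zeta\|+\theta$, which proves \eqref{eq:smooth}.

With $c_\alpha$ from Lemma \ref{lem:lower} and $N_0\ge1$ from Theorem \ref{thm:Cheeger}, take $\theta=c_\alpha/(4N_0)$ and an integer $J\ge C_\theta/\theta$.

Each $S\in\cS$ will carry a list $\xi_1,\dots,\xi_j$ of unit functionals, with $0\le j<J$. We let $W_S$ be the span of the vectors $y_\zeta$, where $\zeta=\pm\xi_1\pm\dots\pm\xi_j$. Start with $Q_*$ and the empty list. The \emph{successors} of $S$ are its maximal proper subcubes $S'$ that are not $(W_S,\alpha)$-flat. We add them to $\cS$, which ensures (2).

For each successor $S'$ the Hahn--Banach theorem provides a unit functional $\xi_{j+1}$ that vanishes on $W_S$ and satisfies $\xi_{j+1}(f(y)-f(y'))>\alpha\ell(S')$ for some $y,y'\in B_{S'}$. Since $\Lip(\xi_{j+1}\circ f)\le1$, Lemma \ref{lem:lower} with $u=0$ gives
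\begin{equation}\label{eq:newdir}
\int_{S'}\Lip(\xi_{j+1}\circ f)\,d\mu\ge c_\alpha\mu(S').
\end{equation}
We give $S'$ the list $\xi_1,\dots,\xi_{j+1}$ if $j+1<J$, and the empty list if $j+1=J$.

Let $\xi_1,\dots,\xi_j$, with $j\le J$, be one of the countably many sequences produced in this way. By \eqref{eq:smooth} and induction,
\[
\|\pm\xi_1\pm\dots\pm\xi_j\|\le C_\theta+j\theta\le2J\theta
\]
for every choice of signs. For almost every $x$, the kernel of the seminorm $\nu(c)=\Lip(\sum_ic_i\,\xi_i\circ f)(x)$ has codimension at most $N_0$. An Auerbach basis of the quotient gives at most $N_0$ linear forms $l_m$ on $\R^j$ with $\max_m|l_m|\le\nu\le\sum_m|l_m|$. Denote by $e_i$ the standard basis of $\R^j$. For each $m$, the sum $\sum_i|l_m(e_i)|$ is the value of $l_m$ at a vector of signs, so it is at most $2J\theta$. Thus
\begin{equation}\label{eq:sumLip}
\sum_{i\le j}\Lip(\xi_i\circ f)(x)\le2N_0J\theta=\frac{c_\alpha J}{2}\qquad\text{for almost every }x .
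\end{equation}

Let $S\in\cS$ carry the empty list, and let $U_j$ be the union of the cubes reached from $S$ in $j$ steps of succession. We sum \eqref{eq:newdir} over the first $J$ steps and use \eqref{eq:sumLip}:
\[
c_\alpha J\mu(U_J)\le c_\alpha\sum_{j=1}^J\mu(U_j)\le\frac{c_\alpha J}{2}\mu(S).
\]
So $\mu(U_J)\le\mu(S)/2$, and the measures of the cubes with empty list add up to at most $2\mu(Q_*)$. Every member of $\cS$ is reached from one of them in fewer than $J$ steps, which gives (1).
\end{proof}

\section{The proof of Theorem \ref{thm:main} and its corollary}\label{sec:main}

\begin{proof}[Proof of Theorem \ref{thm:main}]
\textbf{Step 1: the degenerate part.} Let $0<\beta<1$. Denote by $G$ the set of $x\in B_0$ for which there is no $r\in(0,r_0]$ such that $f(B(x,r))$ lies within distance $\beta r$ of an affine subspace of dimension at most $k-1$.

For $x\in B_0\setminus G$ pick such a radius $r_x$. Then $f(B(x,r_x))$ is covered by $C\beta^{1-k}$ sets of diameter at most $4\beta r_x$. By the $5r$-covering lemma, $B_0\setminus G$ is covered by countably many of these balls for which the balls $B(x,r_x/5)$ are disjoint. Their radii satisfy $\sum r_x^s\le Cr_0^s$, and so
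\begin{equation}\label{eq:garbage1}
\cH^s_\infty(f(B_0\setminus G))\le C\beta^{s+1-k}r_0^s\le\frac\varepsilon2r_0^s .
\end{equation}
Here $C$ depends only on the data. The last inequality fixes $\beta$, and can be achieved because $s+1>k$. From now on constants may depend on $\varepsilon$, $\delta_Y$ and the data.

\medskip
\noindent\textbf{Step 2: nondegenerate cubes.} Suppose that $\ell(Q)\le r_0$ and $x\in G\cap\frac12B_Q$, and let $r=c_0\ell(Q)/2$. By the definition of $G$ we can choose successively $y_1,\dots,y_k\in B(x,r)\subset B_Q$ so that each vector $v_j=f(y_j)-f(x)$ is at distance more than $\beta r$ from the span of the preceding ones. Also $\|v_j\|\le r$. Estimating the coefficients one at a time, starting with the last, we find $\beta_1>0$, depending only on $\beta$ and the data, such that
\begin{equation}\label{eq:indep}
\Big\|\sum_jq_jv_j\Big\|\ge\beta_1\ell(Q)\sum_j|q_j|,\qquad q\in\R^k .
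\end{equation}

Set $\alpha=\beta_1/6$ and take $J$ from Lemma \ref{lem:corona}. Let $W\subset Y$ have dimension at most $2^J$. Norming functionals for a $\frac12$-net in the unit sphere of $W$ define a linear map $\pi_W:Y\to\R^n$ such that
\[
|\pi_Wy|_\infty\le\|y\|\ \text{ on }Y,\qquad|\pi_Wy|_\infty\ge\tfrac12\|y\|\ \text{ on }W .
\]
After adding zero coordinates, $n$ depends only on $J$. The map
\[
\varphi_W=n^{-1/2}\pi_W\circ f
\]
is $1$-Lipschitz into Euclidean $\R^n$.

Assume in addition that $Q$ is $(W,\alpha)$-flat. Then each $v_j$ is within $\alpha\ell(Q)$ of $W$, and \eqref{eq:indep} gives
\[
\Big|\sum_jq_j\pi_Wv_j\Big|\ge\Big(\frac{\beta_1}2-\frac{3\alpha}2\Big)\ell(Q)\sum_j|q_j|\ge\frac{\beta_1}4\ell(Q)|q| .
\]
So $q\mapsto\sum_jq_j\pi_Wv_j$ is an isomorphism onto a $k$-dimensional subspace $V\subset\R^n$, and its adjoint obeys the same lower bound on $V$. For every unit vector $\xi\in V$ there is thus an index $j$ with
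\[
|\xi\cdot\varphi_W(y_j)-\xi\cdot\varphi_W(x)|\ge\frac{\beta_1}{4\sqrt{nk}}\,\ell(Q).
\]
Lemma \ref{lem:lower} now gives a constant $b\in(0,1]$ for which the following holds:
\begin{equation}\label{eq:nondeg}
\begin{gathered}
\text{if $\ell(Q)\le r_0$, $Q$ is $(W,\alpha)$-flat and $\tfrac12B_Q$ meets $G$,}\\
\text{then $Q$ is $b$-nondegenerate for $\varphi_W$.}
\end{gathered}
\end{equation}

\medskip
\noindent\textbf{Step 3: packing.} Take $\Lambda$ from Theorem \ref{thm:packing} for these values of $n$ and $b$. Call a cube $R$ \emph{marked} if $\ell(R)\le r_0$, $R$ meets $G$, and $R$ is $\Lambda$-folded for $f$. Such a cube is $\Lambda$-folded for every $\varphi_W$.

Let $Q_*$ be a cube that meets $B_0$ and has $\varrho r_0<\ell(Q_*)\le r_0$, and let $\cS$ be given by Lemma \ref{lem:corona}. Fix $S\in\cS$ and a child $Q_0$ of $S$. Let $\cB$ consist of the marked cubes in $\cD(Q_0)\setminus\cS$ whose nearest ancestor in $\cS$ is $S$.

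Suppose that $Q\in\cD(Q_0)$ and that $\frac12B_Q$ contains a member of $\cB\cap\cD(Q)$. Then $\frac12B_Q$ meets $G$. Moreover $Q\notin\cS$ and its nearest ancestor in $\cS$ is $S$, so $Q$ is $(W_S,\alpha)$-flat. By \eqref{eq:nondeg}, Theorem \ref{thm:packing} applies to $\cB$ and $\varphi_{W_S}$, and gives $\sum_{R\in\cB}\mu(R)\le C\mu(Q_0)$.

We sum over $Q_0$ and $S$, add the cubes of $\cS$ themselves, and use Lemma \ref{lem:corona}(1). Since the cubes $Q_*$ are disjoint and lie in $2B_0$, we arrive at
\begin{equation}\label{eq:marked}
\sum_{R\text{ marked}}\mu(R)\le Cr_0^s .
\end{equation}

Let $Z$ be the set of points that lie in more than $N_1$ marked cubes. By \eqref{eq:marked}, $\mu(Z)\le Cr_0^s/N_1$. The set $Z$ is a disjoint union of cubes and $f$ is $1$-Lipschitz. Hence, for a suitable integer $N_1$,
\begin{equation}\label{eq:garbage2}
\cH^s_\infty(f(Z))\le C\mu(Z)\le\frac\varepsilon2r_0^s .
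\end{equation}

\medskip
\noindent\textbf{Step 4: coding.} Two distinct marked cubes of the same sidelength $\ell$ are \emph{neighbours} if their distance is at most $\Lambda\ell/\varrho$. Each marked cube has at most $\Delta$ neighbours, for an integer $\Delta\le C\Lambda^s$.

We assign a word in an alphabet of $\Delta+1$ letters to each cube, one generation at a time. Cubes with $\ell(Q)>r_0$ are given the empty word, and an unmarked cube inherits the word of its parent. The finitely many marked cubes of a generation are treated in order of nonincreasing length of the parent's word. If that length is $m$, the cube receives the parent's word followed by one letter, chosen different from the $(m+1)$-st letter of each neighbour already treated. Those neighbours have words of length at least $m+1$. In this way the words of any two neighbours have different letters at some common position, and so do the words of their descendants.

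For $x\in G\setminus Z$, the words of the cubes containing $x$ stabilize at a word of length at most $N_1$. This splits $G\setminus Z$ into at most $(\Delta+2)^{N_1}$ classes.

Let $x\ne y$ belong to the same class. Choose the generation whose sidelength $\ell$ satisfies $\Lambda\ell\le d(x,y)<\Lambda\ell/\varrho$, and note that $\ell\le2r_0/\Lambda\le r_0$. If $\|f(x)-f(y)\|\le\ell$, the cubes of this generation containing $x$ and $y$ would be distinct, marked and neighbours. Then $x$ and $y$ would have different words. Therefore
\[
\|f(x)-f(y)\|>\ell>\frac\varrho\Lambda\,d(x,y).
\]
The closures of the classes are the required sets $E_j$, with $N$ any integer above $(\Delta+2)^{N_1}$ and $\Lambda/\varrho$, and with empty sets added if necessary. The rest of $B_0$ is contained in $(B_0\setminus G)\cup Z$, so \eqref{eq:garbage1} and \eqref{eq:garbage2} give the bound on its image.
\end{proof}

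\begin{proof}[Proof of Corollary \ref{cor:UR}]
By regularity, $\mu$ is comparable to the Hausdorff measure $\cH^k$ on $X$. Assume (1), and apply Theorem \ref{thm:main} with $Y=\R^k$ and $\varepsilon$ a small multiple of $\theta$, so that $|f(B\setminus\bigcup_jE_j)|\le\theta r^k/2$. Some $E_j$ then satisfies
\[
\frac{\theta r^k}{2N}\le|f(E_j)|\le C\mu(E_j),
\]
which gives (2). Conversely, extend the bi-Lipschitz embedding of $E$ to $X$ one coordinate at a time, and divide by the Lipschitz constant of the extension. The image of $E$ has measure at least $cr^k$, which gives (1).
\end{proof}

\section{Appendix: the constancy lemma}\label{sec:appendix}

We include a proof of Lemma \ref{lem:constancy}, along the lines of \cite{Al,DR}. The mollifier $\omega_h$ is as in Section \ref{sec:gain}, and constants now depend only on $k$.

\begin{lemma}\label{lem:compact}
Let $A\ge1$ and $0<\delta\le1$. Suppose that $0\le w\in L^1(\R^k)$ vanishes outside $4D$ and satisfies \eqref{eq:weakBV}. Then
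\[
\|w-w*\omega_h\|_{L^1}\le CA\big(\delta^{1/(k+1)}+h^{1/2}\big),\qquad0<h\le1 .
\]
\end{lemma}

\begin{proof}
Dividing by $A$, we may assume $A=1$. By the Hahn--Banach and Riesz theorems there are finite measures $b_{mj}$ and $\tau_m$, of total variation at most $C\delta$ and $C$ respectively, such that
\[
\partial_mw=\sum_j\partial_jb_{mj}+\tau_m,\qquad m=1,\dots,k .
\]
Multiply this identity by a cutoff equal to $1$ near $4D$, and move the terms containing its derivatives into $\tau_m$. We may then assume that all the measures are supported in $5D$. After a mollification, which is removed at the end, $w$, $b_{mj}$ and $\tau_m$ are smooth and supported in $6D$.

Let $\Gamma$ be the fundamental solution of the Laplacian. Then $w=w_1+w_2$, where
\[
w_1=\sum_{m,j}\partial_m\Gamma*\partial_jb_{mj},\qquad w_2=\sum_m\partial_m\Gamma*\tau_m .
\]
The second order Riesz transforms are of weak type $(1,1)$, so
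\[
|\{|w_1|>u\}|\le C\delta/u,\qquad u>0.
\]
Since $|\nabla\Gamma(y)|\le C|y|^{1-k}$, we have $\int_\Omega|w_2|\le C|\Omega|^{1/k}$ for every measurable $\Omega$. As $w\ge0$, the negative part of $w_1$ satisfies $w_1^-\le|w_2|$. Splitting according to whether $|w_1|\le u$, with $u=\delta^{1/(k+1)}$, we get
\[
\int_{9D}w_1^-\le Cu+C(\delta/u)^{1/k}\le C\delta^{1/(k+1)} .
\]
Fix a smooth $\zeta$ with $0\le\zeta\le1$, equal to $1$ on $8D$ and supported in $9D$. The functions $\partial_m\Gamma*\partial_j\zeta$ are bounded, so $|\int\zeta w_1|\le C\delta$. Hence
\[
\int_{8D}|w_1|\le\int\zeta w_1+2\int\zeta w_1^-\le C\delta^{1/(k+1)} .
\]
For $|y|\le1$ we have $\|\nabla\Gamma(\cdot+y)-\nabla\Gamma\|_{L^1(B(0,13))}\le C|y|^{1/2}$, and therefore
\[
\|w_2-w_2*\omega_h\|_{L^1(7D)}\le Ch^{1/2}.
\]
Since $w-w*\omega_h$ vanishes outside $7D$, the last two estimates prove the lemma.
\end{proof}

\begin{proof}[Proof of Lemma \ref{lem:constancy}]
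In case (1), Lemma \ref{lem:compact} and the bound $w*\omega_h\le CAh^{-k}$ give
\[
\int_\Omega w\le CA\big(\delta^{1/(k+1)}+h^{1/2}+\delta h^{-k}\big).
\]
This is at most $\sigma$ if we choose first $h$ and then $\delta$ small enough.

In case (2), take a smooth cutoff $\zeta$ with $0\le\zeta\le1$, equal to $1$ on $\frac72D$ and supported in $4D$. From
\[
\int\zeta w\,\nabla\psi=\int w\,\nabla(\zeta\psi)-\int w\,\psi\nabla\zeta
\]
we see that $\zeta w$ satisfies \eqref{eq:weakBV} with $CA$ in place of $A$. For $h\le1/2$, Lemma \ref{lem:compact} then gives
\[
\|w-w*\omega_h\|_{L^1(3D)}\le CA\big(\delta^{1/(k+1)}+h^{1/2}\big).
\]
Testing the hypothesis with translates of $\omega_h$ shows that $|\nabla(w*\omega_h)|\le C\delta h^{-k-1}$ on $3D$. Consequently
\[
\int_{3D}|w-w_{3D}|\le CA\big(\delta^{1/(k+1)}+h^{1/2}+\delta h^{-k-1}\big),
\]
and we again choose first $h$ and then $\delta$.
\end{proof}

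\begin{thebibliography}{MTW}

\bibitem[Al]{Al} W. K. Allard, \emph{An integrality theorem and a regularity theorem for surfaces whose first variation with respect to a parametric elliptic integrand is controlled}, Proc. Sympos. Pure Math. \textbf{44} (1986).

\bibitem[AS]{AS} S. N. Armstrong and C. K. Smart, \emph{Quantitative stochastic homogenization of convex integral functionals}, Ann. Sci. \'Ec. Norm. Sup\'er. \textbf{49} (2016).

\bibitem[Az]{Az} J. Azzam, \emph{Poincar\'e inequalities and uniform rectifiability}, Rev. Mat. Iberoam. \textbf{37} (2021); arXiv:1908.06420.

\bibitem[Ch]{Ch} J. Cheeger, \emph{Differentiability of Lipschitz functions on metric measure spaces}, Geom. Funct. Anal. \textbf{9} (1999).

\bibitem[Chr]{Chr} M. Christ, \emph{A $T(b)$ theorem with remarks on analytic capacity and the Cauchy integral}, Colloq. Math. \textbf{60/61} (1990).

\bibitem[DM]{DM} G. Dal Maso and L. Modica, \emph{Nonlinear stochastic homogenization and ergodic theory}, J. Reine Angew. Math. \textbf{368} (1986).

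\bibitem[Da]{Da} G. David, \emph{Morceaux de graphes lipschitziens et int\'egrales singuli\`eres sur une surface}, Rev. Mat. Iberoam. \textbf{4} (1988).

\bibitem[DS1]{DS1} G. David and S. Semmes, \emph{Singular integrals and rectifiable sets in $\R^n$}, Ast\'erisque \textbf{193} (1991).

\bibitem[DS2]{DS2} G. David and S. Semmes, \emph{Quantitative rectifiability and Lipschitz mappings}, Trans. Amer. Math. Soc. \textbf{337} (1993).

\bibitem[DS3]{DS3} G. David and S. Semmes, \emph{Fractured fractals and broken dreams}, Oxford University Press, 1997.

\bibitem[GCD]{GCD} G. C. David, \emph{Bi-Lipschitz pieces between manifolds}, Rev. Mat. Iberoam. \textbf{32} (2016).

\bibitem[DK]{DK} G. C. David and K. Kinneberg, \emph{Lipschitz and bi-Lipschitz maps from PI spaces to Carnot groups}, Indiana Univ. Math. J. \textbf{69} (2020); arXiv:1711.03533.

\bibitem[DR]{DR} G. De Philippis and F. Rindler, \emph{On the structure of $\mathcal A$-free measures and applications}, Ann. of Math. \textbf{184} (2016).

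\bibitem[En]{En} P. Enflo, \emph{Banach spaces which can be given an equivalent uniformly convex norm}, Israel J. Math. \textbf{13} (1972).

\bibitem[HeK]{HeK} J. Heinonen and P. Koskela, \emph{Quasiconformal maps in metric spaces with controlled geometry}, Acta Math. \textbf{181} (1998).

\bibitem[HS]{HS} J. Heinonen and S. Semmes, \emph{Thirty-three yes or no questions about mappings, measures, and metrics}, Conform. Geom. Dyn. \textbf{1} (1997).

\bibitem[HyK]{HyK} T. Hyt\"onen and A. Kairema, \emph{Systems of dyadic cubes in a doubling metric space}, Colloq. Math. \textbf{126} (2012).

\bibitem[Jo]{Jo} P. W. Jones, \emph{Lipschitz and bi-Lipschitz functions}, Rev. Mat. Iberoam. \textbf{4} (1988).

\bibitem[Jou]{Jou} J.-L. Journ\'e, \emph{Calder\'on--Zygmund operators, pseudo-differential operators and the Cauchy integral of Calder\'on}, Lecture Notes in Math. 994, Springer, 1983.

\bibitem[Ke]{Ke} S. Keith, \emph{A differentiable structure for metric measure spaces}, Adv. Math. \textbf{183} (2004).

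\bibitem[La]{La} T. J. Laakso, \emph{Ahlfors $Q$-regular spaces with arbitrary $Q>1$ admitting weak Poincar\'e inequality}, Geom. Funct. Anal. \textbf{10} (2000).

\bibitem[LLR]{LLR} E. Le Donne, S. Li and T. Rajala, \emph{Ahlfors-regular distances on the Heisenberg group without biLipschitz pieces}, Proc. Lond. Math. Soc. \textbf{115} (2017).

\bibitem[LN]{LN} J. R. Lee and A. Naor, \emph{Extending Lipschitz functions via random metric partitions}, Invent. Math. \textbf{160} (2005).

\bibitem[Li]{Li} S. Li, \emph{BiLipschitz decomposition of Lipschitz maps between Carnot groups}, Anal. Geom. Metr. Spaces \textbf{3} (2015); arXiv:1501.04610.

\bibitem[MTW]{MTW} J. M. Mackay, J. T. Tyson and K. Wildrick, \emph{Modulus and Poincar\'e inequalities on non-self-similar Sierpi\'nski carpets}, Geom. Funct. Anal. \textbf{23} (2013).

\bibitem[Me]{Me} W. Meyerson, \emph{Lipschitz and bilipschitz maps on Carnot groups}, Pacific J. Math. \textbf{263} (2013).

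\bibitem[PR]{PR} C. P\'erez and E. Rela, \emph{Degenerate Poincar\'e--Sobolev inequalities}, Trans. Amer. Math. Soc. \textbf{372} (2019).

\bibitem[Sc]{Sc} R. Schul, \emph{Bi-Lipschitz decomposition of Lipschitz functions into a metric space}, Rev. Mat. Iberoam. \textbf{25} (2009).

\bibitem[Se1]{Se1} S. Semmes, \emph{Finding curves on general spaces through quantitative topology, with applications to Sobolev and Poincar\'e inequalities}, Selecta Math. \textbf{2} (1996).

\bibitem[Se2]{Se2} S. Semmes, \emph{Some novel types of fractal geometry}, Oxford University Press, 2001.

\end{thebibliography}

\end{document}
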